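\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{examples}[subsection]{Examples}
\newtheorem{remark}[subsection]{Remark}
\newenvironment{demo}[1]{\par\smallskip\noindent{\bf #1.}}{\par\smallskip}
\numberwithin{equation}{subsection}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\p{\partial}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\la{\lambda}
\def\La{\Lambda}
\def\om{\omega}
\def\Om{\Omega}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\bm{\mathbf{m}}

\title[Definable hyperbolic polynomials and the Cauchy problem]
{Hyperbolic polynomials with definable coefficients and the Cauchy problem}
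\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hyperbolic polynomials, o-minimality, weakly hyperbolic equations}
\subjclass[2020]{35L80, 35L30, 26C10, 03C64}

\begin{document}

\begin{abstract}
We prove that the Cauchy problem for $u_{tt}=a(t,x)\Delta u$ is well posed in $C^\infty$, in every space dimension, if the bounded smooth function $a\ge0$ is real analytic or, more generally, locally definable in an o-minimal structure. The function $a$ may vanish to infinite order.
The same holds for hyperbolic operators of any order with definable principal part, provided that all gaps between the characteristic roots are comparable to the largest root and the lower order terms satisfy a Levi condition.
The main step is a theorem on definable hyperbolic polynomials in several parameters: their roots do not oscillate along causal curves, although these curves need not be definable.
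\end{abstract}

\maketitle

\section{Introduction}

A real monic polynomial is hyperbolic if it has no non-real roots. If its coefficients are smooth functions of parameters, then its ordered roots are locally Lipschitz, by Bronshtein's theorem \cite{Br79}, \cite{PR15}. In general they cannot be chosen smooth, not even for one parameter; see the survey \cite{PR23}. Rainer \cite{Ra11} showed that oscillation is the only obstacle in one parameter: smooth coefficients which are definable in an o-minimal structure admit smooth roots, however flat they may be. For several parameters this is false.

One of the main reasons for studying these roots is the Cauchy problem, where oscillation plays a similar role. The model case is
\begin{equation*}
u_{tt}=a(t,x)\,\Delta u,\qquad a\ge0,\quad x\in\R^d. \tag{$*$}
\end{equation*}
Colombini and Spagnolo \cite{CS82} found an oscillating smooth function $a(t)$ for which $(*)$ is not well posed in $C^\infty$. The problem is well posed if $a=a(t)$ is real analytic \cite{CJS83}, and under Oleinik's differential inequality \cite{Ol70}. For $d=1$, Nishitani \cite{Ni80} proved well-posedness for every real analytic $a(t,x)\ge0$, and later he determined the admissible lower order terms \cite{Ni84}. His method rests on the zeros of $a(\cdot,x)$ as functions of the single variable $x$. For $d\ge2$ there are results under further hypotheses on the way in which $a$ vanishes; see \cite{DA94}, \cite{HHL06}, \cite{Ha10}, \cite{HL15}. We know of none that covers all analytic $a\ge0$. For equations of higher order, well-posedness is known under a separation condition on the roots if the coefficients depend only on $t$ and degenerate to finite order \cite{CO99}, or if they depend only on a single space variable \cite{ST07}.

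We show in this paper that the absence of oscillation suffices, in every dimension. \emph{The Cauchy problem for $(*)$ is well posed in $C^\infty$ whenever $a$ is smooth and bounded and the number of monotonicity intervals of $t\mapsto a(t,x)$ is locally bounded in $x$} (theorem \ref{second}). This covers all definable $a$, in particular analytic, quasianalytic, and many infinitely flat ones. The theorem also covers all smooth $a$ which vanish to finite order in $t$. More generally, \emph{a hyperbolic operator of any order with definable principal part has a well posed Cauchy problem, if all gaps between its characteristic roots are comparable to the largest root and a Levi condition holds} (theorem \ref{main}). The loss of derivatives is finite and does not depend on the Sobolev index. To our knowledge the results for flat coefficients and for higher order are new even if $d=1$.

The proofs rest on a property of the roots which survives in several parameters (theorem \ref{var} and corollary \ref{roots}). Call a curve $x=\ga(t)$ causal if its speed is at most a constant times $\de+\max_j|\la_j|$, where the $\la_j$ are the roots. Along every causal curve, $|\p_t\la_j|/(\de+\max_i|\la_i|)$ has an integral of size $O(\log(1/\de))$. For constant $\ga$ this is the estimate behind \cite{CJS83}. A general causal curve is not definable, and it may cross a definable hypersurface infinitely often. The supremum of such integrals over all causal curves ending at a given point is the weight in our energy estimate. It replaces the explicit weights of \cite{Ol70} and \cite{Ni80}, and it requires no information on the zero set of $a$.

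\section{Definable functions and oscillation}

\subsection{Oscillation}\label{osc}
Throughout, $\Om=[0,T]\times\R^d$. A continuous real function on a compact interval is \emph{$N$-monotone} if the interval can be cut into at most $N$ pieces on each of which the function is weakly monotone. If the increments of such a function over $k$ successive non-overlapping intervals are non-zero and alternate in sign, then $k\le N$.

A continuous function $c:\Om\to\R$ is \emph{non-oscillating} if for each ball $B\subseteq\R^d$ there is an $N$ such that $c(\cdot,x)$ is $N$-monotone for all $x\in B$. We put
\[
Dc(t,x):=\liminf_{h\to0}\frac{|c(t+h,x)-c(t,x)|}{|h|}.
\]
This equals $|\p_tc|$ wherever the derivative exists.

\subsection{Definable functions}\label{def}
Fix an o-minimal structure on $(\R,+,\cdot)$; see \cite{vdD98}. A function on $\Om$ is \emph{locally definable} if its restriction to $[0,T]\times B$ is definable for every ball $B$. By the monotonicity theorem and uniform finiteness \cite[Ch.~3]{vdD98}, continuous locally definable functions are non-oscillating. We use nothing else about definability.

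For suitable structures the following functions are locally definable: functions $h$ which are real analytic near $\Om$, the flat functions $e^{-1/h^2}$ \cite{vdDM94}, and the functions of a quasianalytic Denjoy--Carleman class \cite{RSW03}.

\begin{lemma}\label{trace}
Let $J$ be a compact interval and $\Phi:J\times J\to[-A,A]$. Suppose that $\Phi(\cdot,s)$ is $N$-monotone for each $s$, and that $\Phi(t,\cdot)$ is $A'$-Lipschitz for each $t$. Then the total variation of $t\mapsto\Phi(t,t)$ is at most $2^{N+2}(A+A'|J|)$.
\end{lemma}

\begin{demo}{Proof}
We construct a Jordan decomposition which is stable in the sup norm. For continuous $\psi$ on $J=[u,v]$ let $M\psi(t):=\max_{[u,t]}\psi$ and $R\psi:=M\psi-\psi$. (This is Skorokhod's reflection map.) Then $R\psi\ge0$, $R\psi(u)=0$, and $R\psi$ is monotone on every interval on which $\psi$ is.

Let $I_1,\dots,I_N$ be successive monotonicity intervals of $\psi$. We claim that $R^k\psi$ vanishes on $I_1\cup\dots\cup I_{k-1}$, for $k\ge1$. Indeed, if this holds for $k$, then $R^k\psi$ is non-negative and monotone on $I_k$ and vanishes at its left endpoint. So it is non-decreasing on $I_1\cup\dots\cup I_k$, and $R^{k+1}\psi$ vanishes there. Thus $R^{N+1}\psi=0$ and
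\[
\psi=\sum_{k=0}^N(-1)^kMR^k\psi .
\]
Each $MR^k\psi$ is non-decreasing, and $MR^k$ is $2^k$-Lipschitz for the sup norm.

Apply this to $\psi=\Phi(\cdot,s)$ and put $m_k(t,s):=(MR^k\Phi(\cdot,s))(t)$. Then $|m_k|\le2^kA$, and $m_k(t,t)+2^kA't$ is non-decreasing. So $m_k(t,t)$ has variation at most $2^{k+1}(A+A'|J|)$. Summing over $k$ gives the result.
\qed\end{demo}

\begin{lemma}\label{glaeser}
Let $a\ge0$ and $c$ be smooth on $\Om$, with all derivatives bounded.
\begin{enumerate}
\item $\sqrt a$ is Lipschitz in $x$, uniformly in $t$.
\item If $|c|\le Ca^{l/2}$ for some $l\in\N$, then $|\p_x^\nu c|\le C'a^{(l-|\nu|)/2}$ for $|\nu|\le l$.
\end{enumerate}
\end{lemma}

\begin{demo}{Proof}
(1) is Glaeser's inequality \cite{Gl63}. For (2), fix $(t,x)$ and $\varrho>\sqrt{a(t,x)}$. By (1), $c(t,\cdot)=O(\varrho^l)$ on the ball of radius $\varrho$ about $x$. So the same holds for its Taylor polynomial of degree $l-1$ at $x$. The coefficients of order $|\nu|$ of this polynomial are therefore $O(\varrho^{l-|\nu|})$.
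\qed\end{demo}

\section{Roots along causal curves}

\subsection{}\label{causal}
Let $L\ge1$, and let $r:\Om\to[0,L]$ be continuous, $L$-Lipschitz in $x$, and $N$-monotone in $t$ for every $x$. One may think of $r$ as the modulus of the largest root. For $0<\de\le1/2$ the function $\rho:=(r^2+\de^2)^{1/2}$ is again $L$-Lipschitz in $x$ and $N$-monotone in $t$.

A Lipschitz curve $\ga$ in $\R^d$, defined on a compact subinterval of $[0,T]$, is \emph{causal} if
\[
|\dot\ga(t)|\le L\rho_\ga(t)\quad\text{a.e.},\qquad\text{where }\rho_\ga(t):=\rho(t,\ga(t)).
\]
An interval is \emph{short} if its length is at most $1/(4L^2)$. If $t$ and $t_0$ lie in a short interval $I$, then
\begin{equation}\label{close}
|\rho(t,\ga(t_0))-\rho_\ga(t)|\le\tfrac14\max_I\rho_\ga .
\end{equation}

\begin{lemma}\label{peaks}
Let $\ga$ be causal. Let $s_0<s_1<\dots<s_k$ be points of a short interval such that
\[
H_i:=\max_{[s_{i-1},s_i]}\rho_\ga\ge4\max\{\rho_\ga(s_{i-1}),\rho_\ga(s_i)\},\qquad1\le i\le k .
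\]
Then $k\le2^N$.
\end{lemma}

\begin{demo}{Proof}
Suppose that $k\ge2^g-1$. It is enough to show that $2g\le N$.

Let $B_1:=\{1,\dots,k\}$. Given a block $B_l$ of consecutive indices, choose $i_l\in B_l$ with $H_{i_l}$ maximal. Let $B_{l+1}$ be the larger of the two blocks into which $i_l$ divides $B_l$. Then $|B_l|\ge2^{g-l+1}-1$, so we obtain $g$ distinct indices $i_1,\dots,i_g$.

The intervals $I_l:=\bigcup_{i\in B_l}[s_{i-1},s_i]$ are nested, and $\max_{I_l}\rho_\ga=H_{i_l}$. Choose $t_0\in I_g$ and put $\psi:=\rho(\cdot,\ga(t_0))$. By \eqref{close}, we have $|\psi-\rho_\ga|\le H_{i_l}/4$ on $I_l$. Hence $\psi\le H_{i_l}/2$ at both endpoints of $[s_{i_l-1},s_{i_l}]$, and $\psi\ge3H_{i_l}/4$ at some interior point. So $\psi$ rises and falls on each of $g$ non-overlapping intervals. Since $\psi$ is $N$-monotone, $2g\le N$.
\qed\end{demo}

\begin{theorem}\label{var}
In the setting of \ref{causal}, let $l\ge1$. Let $c:\Om\to\R$ be continuous, $N$-monotone in $t$, and Lipschitz in $x$. Suppose that $|c|\le Lr^l$ and, for each $t$, that $|\nabla_xc|\le Lr^{l-1}$ a.e. Then every causal curve satisfies
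\[
\int\frac{Dc(t,\ga(t))}{\rho_\ga(t)^l}\,dt\le C\log\frac1\de,
\]
where $C$ depends only on $L$, $N$, $T$, and $l$.
\end{theorem}

\begin{demo}{Proof}
We may assume that $\ga$ is defined on a short interval. Let $t_0$ be its left endpoint. Let $t_{j+1}$ be the first time after $t_j$ at which $\rho_\ga/\rho_\ga(t_j)$ equals $4$ or $1/4$. By continuity this process stops, and it cuts the interval into finitely many pieces.

\begin{claim*}[1]
The number of pieces is at most $C\log(1/\de)$.
\end{claim*}

Let $j_1<\dots<j_k$ be the interior local maxima of the sequence $\rho_\ga(t_j)$. Put $s_0:=t_{j_1-1}$ and $s_k:=t_{j_k+1}$. For $0<i<k$ let $s_i$ be a minimum point of $\rho_\ga$ on $[t_{j_i},t_{j_{i+1}}]$. Lemma \ref{peaks} applies and gives $k\le2^N$. So the sequence consists of at most $2^{N+1}+2$ monotone runs. Since $\de\le\rho\le L+1$, each run has at most $\log_4((L+1)/\de)$ steps.

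\begin{claim*}[2]
The integral over each piece $J$ is at most $C$.
\end{claim*}

There is an $H>0$ with $H/4\le\rho_\ga\le4H$ on $J$. So $\ga$ is $4LH$-Lipschitz on $J$. Since $J$ is short, $r(t,x)\le5H$ for $t\in J$ and $x$ in the convex hull of $\ga(J)$. Therefore
\[
\Phi(t,s):=H^{-l}c(t,\ga(s)),\qquad t,s\in J,
\]
is bounded by $C$, is $C$-Lipschitz in $s$, and is $N$-monotone in $t$. By lemma \ref{trace}, the function $\phi(t):=\Phi(t,t)$ has variation at most $C$. So it is differentiable a.e., and $\int_J|\phi'|\le C$. Finally,
\[
|\Phi(t+h,t)-\Phi(t,t)|\le|\phi(t+h)-\phi(t)|+C|h|,
\]
which shows that $H^{-l}Dc(t,\ga(t))\le|\phi'(t)|+C$ a.e. This proves claim (2), and hence the theorem.
\qed\end{demo}

\begin{corollary}\label{roots}
Consider a family of monic hyperbolic polynomials of degree $n$, parameterized by $\Om$. Suppose that the coefficients are definable and of class $C^n$, with bounded derivatives of order $\le n$. Let $\la_1\le\dots\le\la_n$ be the roots and $r:=\max_j|\la_j|$. For each $L$ there is a $C$ such that
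\[
\int\frac{D\la_j(t,\ga(t))}{r(t,\ga(t))+\de}\,dt\le C\log\frac1\de
\]
for all $j$, all $0<\de\le1/2$, and all Lipschitz curves with $|\dot\ga|\le L(r(t,\ga)+\de)$.
\end{corollary}

\begin{demo}{Proof}
The functions $\la_j$ and $r$ are bounded, continuous, and definable. So they are $N$-monotone in $t$, with $N$ independent of $x$. They are uniformly Lipschitz in $x$, by Bronshtein's theorem with uniform bounds \cite{PR15}. Apply theorem \ref{var} with $c=\la_j$ and $l=1$.
\qed\end{demo}

\begin{example}
Let the roots be $\pm(t-x)$ near the origin of $\R^2$. For $\ga=0$ the integral in \ref{roots} has size $\log(1/\de)$, so the estimate is sharp. For $\ga(t)=t$ it has size $1/\de$, so the restriction on the speed is needed.
\end{example}

\section{Symmetrizers for strictly hyperbolic polynomials}

Our weights will be merely Lipschitz. So we need an energy density which is positive pointwise, and not only after integration. The following lemma provides one. For a single polynomial it is essentially due to Kummer \cite{Ku17}. We give a proof because we need the dependence on the coefficients. Its first step follows an idea of Reznick \cite{Re95}.

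\subsection{}
Let $q(\tau,\xi)$ be a real form of degree $n$ on $\R\times\R^d$, monic in $\tau$. It is \emph{strictly hyperbolic} if $q(\cdot,\xi)$ has $n$ distinct real roots $\la_j(\xi)$ for each $\xi\ne0$. For $k\ge n-1$ let $\bm(\tau,\xi)$ be the column of all monomials $\tau^i\xi^\al$ with $i<n$ and $i+|\al|=k$.

\begin{lemma}\label{sym}
Let $\cK$ be a compact set of strictly hyperbolic forms of degree $n$. There exist $k\ge n-1$ and real symmetric matrices $S_0(q),\dots,S_d(q)$, depending polynomially on $q$, such that for all $q\in\cK$ the matrix $S_0(q)$ is positive definite and
\begin{equation}\label{pencil}
\Big(\tau S_0(q)-\sum_{j=1}^d\xi_jS_j(q)\Big)\bm(\tau,\xi)=q(\tau,\xi)\,y_q(\xi).
\end{equation}
Here $y_q$ is a column of forms of degree $k-n+1$ in $\xi$, which depends polynomially on $q$.
\end{lemma}

\begin{demo}{Proof}
(I) Let $q'=\p_\tau q$ and consider the Bezoutian
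\[
\frac{q(\tau,\xi)q'(\sigma,\xi)-q(\sigma,\xi)q'(\tau,\xi)}{\tau-\sigma}
=\sum_{j}\prod_{h\ne j}(\tau-\la_h)(\sigma-\la_h)=\sum_{i,l<n}B_{il}(\xi)\tau^i\sigma^l .
\]
The entry $B_{il}$ is a form of degree $2n-2-i-l$. The matrix $(B_{il})$ is positive definite on the unit sphere, uniformly for $q\in\cK$. On the restrictions to the sphere of the forms of degree $2n-2-i-l$, define
\[
T_{il}\,g(\xi):=\int g(\om)\langle\xi,\om\rangle^{2k-i-l}\,d\om ,
\]
where $d\om$ is the invariant measure on the sphere with $\int\om_1^{2k}d\om=1$. By the Funk--Hecke formula, $T_{il}$ maps this finite dimensional space into itself. It tends to the identity as $k\to\infty$, because the kernel concentrates at $\om=\pm\xi$ and $g$ has the parity of $i+l$. Fix $k$ so large that the matrix with entries $\tilde B_{il}:=T_{il}^{-1}B_{il}$ is positive definite on the sphere for all $q\in\cK$. Define the symmetric matrix $S_0$ by
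\[
J_0:=\bm(\sigma,\eta)^\top S_0\,\bm(\tau,\xi)=\sum_{i,l<n}\int\tilde B_{il}(\om)\,\tau^i\langle\xi,\om\rangle^{k-i}\,\sigma^l\langle\eta,\om\rangle^{k-l}\,d\om .
\]
A form which vanishes on the sphere is zero, so $S_0$ is positive definite. For $\eta=\xi$, the polynomial $J_0$ equals $|\xi|^{2(k-n+1)}$ times the Bezoutian.

(II) Let $W$ be the remainder of $\tau J_0$ upon division by $q(\tau,\xi)$ in the variable $\tau$. Let $W^*$ arise from $W$ by exchanging $(\tau,\xi)$ and $(\sigma,\eta)$. They have degree $<n$ in $\tau$ and in $\sigma$, and their bidegrees are $(k+1,k)$ and $(k,k+1)$. For $\eta=\xi$, the difference $W-W^*$ is congruent to $(\tau-\sigma)J_0$ modulo $q(\tau,\xi)$ and $q(\sigma,\xi)$. By (I) it is congruent to $0$. In view of its degrees in $\tau$ and $\sigma$, it is then equal to $0$.

Fix $i,l<n$ and consider the monomials $\xi^\al\eta^\be$ of bidegree $(k-i+1,k-l)$ or $(k-i,k-l+1)$. Any two of them with the same sum $\al+\be$ are linked by a chain of steps, each of which changes one factor $\xi_j$ into $\eta_j$ or conversely. So a linear combination of them which vanishes for $\eta=\xi$ has the form $\sum_j(\xi_j-\eta_j)G_j$, with $G_j$ of bidegree $(k-i,k-l)$. Applying this to the coefficients of $\tau^i\sigma^l$, we get
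\[
W-W^*=\sum_j(\xi_j-\eta_j)J_j,\qquad J_j=\bm(\sigma,\eta)^\top S_j\,\bm(\tau,\xi).
\]
The $S_j$ can be chosen to depend linearly on $W-W^*$. The identity persists if $S_j$ is replaced by its transpose, so we may take $S_j$ symmetric. The part of bidegree $(k+1,k)$ reads $W=\sum_j\xi_jJ_j$. Since $\tau J_0-W$ is $q(\tau,\xi)$ times the coefficient of $\tau^{n-1}$ in $J_0$, this is \eqref{pencil}.
\qed\end{demo}

\section{The energy estimate}

\subsection{}\label{set}
Let $n\ge2$ and consider the operator
\[
P=\sum_{i+|\al|\le n}c_{i\al}(t,x)\,\p_t^i\p_x^\al,\qquad c_{n0}=1,\quad c_{i\al}\in C^\infty(\Om).
\]
Its principal symbol $p=\sum_{i+|\al|=n}c_{i\al}\tau^i\xi^\al$ is assumed to be hyperbolic in $\tau$, with roots $\la_1\le\dots\le\la_n$. The other coefficients may be complex. Let $a\ge0$ be smooth and bounded. For $0<\de\le1/2$ put $\rho:=(a+\de^2)^{1/2}$ and
\begin{equation}\label{mu}
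\mu:=1+\frac{|\p_ta|}{\rho^2}+\sum_{i+|\al|=n}\frac{|\p_tc_{i\al}|}{\rho^{|\al|}}+\sum_{i+|\al|<n}\frac{|c_{i\al}|}{\rho^{|\al|}} .
\end{equation}
In this section we assume that $a$ and the $c_{i\al}$ are bounded with all their derivatives, and that the following conditions hold.
\begin{enumerate}
\item[(A)] $|\la_j|\le C_*\sqrt a\,|\xi|$ and $\la_{j+1}-\la_j\ge C_*^{-1}\sqrt a\,|\xi|$.
\item[(B)] $|\p_x^\nu c_{i\al}|\le Ca^{(|\al|-|\nu|)/2}$ whenever $i+|\al|<n$ and $1\le|\nu|\le|\al|$.
\item[(C)] For each $L$ there is a $C$ such that $\int\mu(t,\ga(t))\,dt\le C\log(1/\de)$ for all $\de$ and all Lipschitz curves with $|\dot\ga|\le L\rho(t,\ga)$.
\end{enumerate}
Constants are independent of $\de$. They depend on the Sobolev index $s$ only if this is indicated.

\subsection{Regularization}\label{reg}
Let $P_\de$, with coefficients $c^\de_{i\al}$, arise from $P$ by replacing $p$ with
\[
p_\de:=(1-\de^2|\xi|^2\p_\tau^2)^np .
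\]
Put $q(t,x;\tau,\xi):=p_\de(t,x;\tau,\xi/\rho)$. We claim that $q$ takes its values in a compact set $\cK$ of strictly hyperbolic forms, which depends only on $n$, $d$, and $C_*$.

Indeed, let $\cK_0$ be the compact set of hyperbolic forms which satisfy (A) with $a=1$. We may enlarge $C_*$ so that it is non-empty. With $\theta:=\sqrt a/\rho\in[0,1]$ we have
\[
q=\big(1-(1-\theta^2)|\xi|^2\p_\tau^2\big)^n\,\tilde p(\tau,\theta\xi)\quad\text{for some }\tilde p\in\cK_0 .
\]
For real $\epsilon\ne0$, the operator $1+\epsilon\p_\tau$ preserves hyperbolicity, lowers the multiplicity of each multiple root by one, and creates no new multiple roots \cite{Nu68}. So the right-hand side is strictly hyperbolic for all $(\tilde p,\theta)\in\cK_0\times[0,1]$. This proves the claim.

Let $k$ and $S_j=S_j(q)$ be given by lemma \ref{sym}, and put $m:=k-n+1$. Choose $C_0$ such that $|(\langle S_jU,U\rangle)_{j=1}^d|\le C_0\langle S_0U,U\rangle$ on $\cK$. Put $V:=C_0(1+\sup a)^{1/2}$. Then $V$ depends only on $n$, $d$, $C_*$, and $\sup a$.

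By (A), the principal coefficients satisfy $|c_{i\al}|\le Ca^{|\al|/2}$. The difference $c^\de_{i\al}-c_{i\al}$ is a linear combination of terms $\de^{2l}c_{i'\al'}$, where $c_{i'\al'}$ is a principal coefficient, $l\ge1$, and $|\al'|=|\al|-2l$. So lemma \ref{glaeser} and (B) give
\begin{align}
|\p_x^\kappa c^\de_{i\al}|&\le C_\kappa\,\rho^{(|\al|-|\kappa|)_+}\qquad(|\kappa|\ge1),\label{c1}\\
|\p_x^\kappa(c^\de_{i\al}-c_{i\al})|&\le C_\kappa\,\de\,\rho^{(|\al|-1-|\kappa|)_+}\qquad(|\kappa|\ge0),\label{c2}\\
|\nabla_x\rho|+\rho|\nabla_xq|&\le C,\qquad|\p_t\rho|/\rho+|\p_tq|\le C\mu .\label{c3}
\end{align}

\begin{lemma}\label{weight}
For each $\de$ there is a Lipschitz function $\La$ on $\Om$ such that
\[
0\le\La\le C\log(1/\de)\qquad\text{and}\qquad\p_t\La-C_0\rho|\nabla_x\La|\ge\mu\quad\text{a.e.}
\]
\end{lemma}

\begin{demo}{Proof}
We take the value function of a control problem. Let
\[
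\La(t,x):=\sup\int_0^t\mu(t',\ga(t'))\,dt',
\]
where $\ga$ runs through the solutions of $\dot\ga=C_0\rho(t',\ga)\,\om(t')$, $\ga(t)=x$, with $\om$ measurable and $|\om|\le1$. The bounds for $\La$ follow from (C).

For fixed $\de$, the functions $\rho$ and $\mu$ are bounded and Lipschitz. Comparing curves with the same $\om$ and using Gronwall's lemma, we see that $\La$ is Lipschitz in $x$. For $h>0$ we have
\[
\La(t+h,x)=\sup_{\ga(t+h)=x}\Big(\La(t,\ga(t))+\int_t^{t+h}\mu(t',\ga(t'))\,dt'\Big).
\]
So $\La$ is also Lipschitz in $t$. At an interior point where $\La$ is differentiable, this identity with constant $\om$ gives $\p_t\La+C_0\rho\,\langle\om,\nabla_x\La\rangle\ge\mu$ for all $|\om|\le1$.
\qed\end{demo}

\subsection{}
For $s\in\N$ define pointwise
\[
e_s(u)^2:=\sum_{|\nu|\le s}\ \sum_{\substack{i<n\\ i+|\al|\le k}}|\rho^{|\al|}\p_t^i\p_x^{\al+\nu}u|^2,
\qquad
h_s(f)^2:=\sum_{|\nu|\le s}\ \sum_{|\be|\le m}|\rho^{|\be|}\p_x^{\be+\nu}f|^2 .
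\]
Since $\rho$ is bounded, we have
\begin{equation}\label{count}
\rho^j|\p_t^i\p_x^{\al'}u|\le C_j\,e_s(u)\qquad\text{if }i<n\text{ and }|\al'|\le s+\min\{j,k-i\}.
\end{equation}
To see this, write $\al'=\al+\nu$ with $|\al|=(|\al'|-s)_+$.

Below, $X_t$ is either $\R^d$ or the slice $\{|x-x_0|\le R-Vt\}$ of a backward cone. In the first case $u$ belongs to $C^n([0,T];H^\infty)$. In the second case $u$ is smooth on the cone.

\begin{lemma}\label{energy}
There are an integer $M$ and, for each $\de$, a function $w$ with $\de^M\le w\le1$, such that the following holds for all $s\in\N$.
\begin{enumerate}
\item $h_s((P_\de-P)u)\le C_s\,\de\,e_{s+1}(u)$.
\item If $\p_t^iu(0,\cdot)=0$ on $X_0$ for all $i<n$, then
\[
\|w\,e_s(u)(t)\|_{L^2(X_t)}\le C_s\int_0^t\|w\,h_s(P_\de u)(t')\|_{L^2(X_{t'})}\,dt'.
\]
\end{enumerate}
\end{lemma}

\begin{demo}{Proof}
(1) By the Leibniz rule we must estimate
\[
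\rho^{|\be|}\,\p_x^\kappa(c^\de_{i\al}-c_{i\al})\,\p_t^i\p_x^{\al+\be+\nu-\kappa}u,\qquad i<n .
\]
Use \eqref{c2}, and \eqref{count} with $s+1$ in place of $s$ and $j=|\be|+(|\al|-1-|\kappa|)_+$.

(2) Fix $\nu$ with $|\nu|\le s$. Put $v:=\p_x^\nu u$ and $z_{i\al}:=\rho^{|\al|}\p_t^i\p_x^\al v$. Let $q_{i\al}$ be the coefficients of $q$, and for $|\be|\le m$ put
\[
Q_\be:=\sum_{i+|\al|=n}q_{i\al}\,z_{i,\al+\be}=\rho^{|\be|}\sum_{i+|\al|=n}c^\de_{i\al}\,\p_t^i\p_x^{\al+\be}v .
\]
The difference between $Q_\be$ and $\rho^{|\be|}\p_x^{\be+\nu}P_\de u$ consists of two kinds of terms. Those with an undifferentiated lower order coefficient are bounded by $\mu\,e_0(v)$. Those with a coefficient $\p_x^\kappa c^\de_{i\al}$, $|\kappa|\ge1$, have $i<n$. They are bounded by $C_se_s(u)$, by \eqref{c1} and by \eqref{count} with $j=|\be|+(|\al|-|\kappa|)_+$. Hence
\begin{equation}\label{Q}
|Q_\be|\le h_s(P_\de u)+C\mu\,e_0(v)+C_se_s(u).
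\end{equation}
It is essential that the factor in front of $\mu$ does not depend on $s$.

Let $U$ be the column of the $z_{i\al}$ with $i<n$ and $i+|\al|=k$. Let $Z$ be the column of those with $i<n$ and $i+|\al|<k$. By \eqref{c3},
\[
\p_tz_{i\al}=z_{i+1,\al}+O(\mu|z_{i\al}|),\qquad\rho\,\p_{x_j}z_{i\al}=z_{i,\al+(j)}+O(|z_{i\al}|),
\]
where $(j)$ is the $j$th unit multi-index. Substituting $z_{i\al}$ for $\tau^i\xi^\al$ in \eqref{pencil}, we find
\[
\Big|S_0\p_tU-\rho\sum_jS_j\p_{x_j}U\Big|\le C\sum_{|\be|=m}|Q_\be|+C\mu|U| .
\]
If $z_{i\al}$ is an entry of $Z$, then either $z_{i+1,\al}$ is an entry of $U$ or $Z$, or $i+1=n$ and $|\al|<m$. In the latter case $z_{n\al}=Q_\al+O(e_0(v))$. Thus
\[
|\p_tZ|\le C\sum_{|\be|<m}|Q_\be|+C\mu\,e_0(v).
\]

Now sum over $\nu$. Put
\[
\cE:=\sum_\nu\big(\langle S_0U,U\rangle+|Z|^2\big),\qquad\cF_j:=\rho\sum_\nu\langle S_jU,U\rangle .
\]
Then $\cE$ is comparable to $e_s(u)^2$, and $|\cF|\le C_0\rho\,\cE$. By \eqref{c3}, we have $\p_tS_0=O(\mu)$ and $\p_{x_j}(\rho S_j)=O(1)$. Since the $S_j$ are symmetric, \eqref{Q} and the last two estimates give
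\[
\p_t\cE-\operatorname{div}\cF\le C_1\mu\,\cE+C_s\cE+C_sh_s(P_\de u)\,\cE^{1/2},
\]
with $C_1$ independent of $s$. Put $w:=e^{-C_1\La/2}$. By lemma \ref{weight}, we have $\de^M\le w\le1$ for some $M$, and
\[
\p_t(w^2\cE)-\operatorname{div}(w^2\cF)\le C_sw^2\big(\cE+h_s(P_\de u)\,\cE^{1/2}\big)\quad\text{a.e.}
\]
Integrate over $X_t$. The lateral boundary of a cone contributes with the favorable sign, because $|\cF|\le V\cE$. Gronwall's lemma completes the proof.
\qed\end{demo}

\section{The Cauchy problem for definable operators}

\subsection{}
Consider the Cauchy problem
\begin{equation}\label{CP}
Pu=f\quad\text{on }\Om,\qquad\p_t^iu(0,\cdot)=g_i\quad(i<n).
\end{equation}
We call it \emph{well posed} if it has exactly one solution $u\in C^\infty(\Om)$ for all $f\in C^\infty(\Om)$ and $g_i\in C^\infty(\R^d)$, and if there is a finite speed of propagation. We write $\|\cdot\|_s$ for the norm of $H^s(\R^d)$.

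\begin{proposition}\label{exist}
Under the assumptions of \ref{set} we have:
\begin{enumerate}
\item A smooth solution of \eqref{CP} vanishes on a backward cone with speed $V$, if $f$ vanishes on the cone and the $g_i$ vanish on its base.
\item There is an $\ell\in\N$ with the following property. For $f\in C^\infty([0,T];H^\infty)$ and $g_i\in H^\infty$, the problem \eqref{CP} has a solution $u\in C^\infty([0,T];H^\infty)$, and for all $s\in\N$
\begin{equation}\label{loss}
\sum_{i<n}\|\p_t^iu(t)\|_s\le C_s\Big(\sum_{i<n}\|g_i\|_{s+\ell}+\int_0^t\|f(t')\|_{s+\ell}\,dt'\Big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{demo}{Proof}
(1) On the cone we have $P_\de u=(P_\de-P)u$. Applying lemma \ref{energy} $M+1$ times, we get
\[
\de^M\|u(t)\|_{L^2(X_t)}\le C\de^{M+1}\sup_{t'\le t}\|e_{M+1}(u)(t')\|_{L^2(X_{t'})}.
\]
The supremum is bounded independently of $\de$. Let $\de\to0$.

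(2) After subtracting $\sum t^ig_i/i!$ from $u$, we may assume that all $g_i$ vanish. Let $f=\sum_{j\ge0}f_j$ be the Littlewood--Paley decomposition in $x$, and put $\de_j:=4^{-j-1}$.

By \ref{reg}, the operator $P_{\de_j}$ is uniformly strictly hyperbolic. So its Cauchy problem with zero data has a solution operator $G_j:C([0,T];H^\infty)\to C^n([0,T];H^\infty)$; see \cite[\S23.2]{Ho85}. Put $T_j:=(P_{\de_j}-P)G_j$. For $l\ge1$ and $\de=\de_j$, lemma \ref{energy} gives
\[
\|w\,h_s(T_j^lf_j)(t)\|_{L^2}\le C_{s,l}\,\de_j^l\int_0^t\|f_j\|_{s+l+m}\le C_{s,l}\,2^{j(m-l)}\int_0^t\|f_j\|_s .
\]
Let $l_0:=2M+m+1$ and $u_j:=G_j\sum_{l<l_0}T_j^lf_j$. Then $Pu_j=f_j-T_j^{l_0}f_j$. Removing the weight costs a factor $\de_j^{-M}=C2^{2Mj}$. Therefore
\[
\|T_j^{l_0}f_j(t)\|_s\le C_s2^{-j}\int_0^t\|f\|_s,\qquad
\sum_{i<n}\|\p_t^iu_j(t)\|_s\le C_s2^{-j}\int_0^t\|f\|_{s+l_0}.
\]
So $Gf:=\sum_ju_j$ and $Rf:=\sum_jT_j^{l_0}f_j$ converge for every $f\in C([0,T];H^\infty)$, and $PG=1-R$. Since $\|Rf(t)\|_s\le C_s\int_0^t\|f\|_s$, the Neumann series of $1-R$ converges in each $C([0,T];H^s)$. Then $u:=G(1-R)^{-1}f$ solves the problem and satisfies \eqref{loss}. Smoothness in $t$ follows from the equation.
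\qed\end{demo}

\begin{theorem}\label{main}
Let $P=\sum_{i+|\al|\le n}c_{i\al}\p_t^i\p_x^\al$, where $c_{n0}=1$, have smooth coefficients on $\Om$. Suppose that its principal symbol is hyperbolic, with roots $\la_1\le\dots\le\la_n$, and has locally definable coefficients. Assume that
\[
\la^*(t,x):=\max\{|\la_j(t,x,\xi)|:1\le j\le n,\ |\xi|=1\}
\]
is bounded and that the following conditions hold.
\begin{enumerate}
\item There is a $c>0$ such that $\la_{j+1}-\la_j\ge c\,\la^*|\xi|$ for all $j<n$.
\item On each compact subset of $\Om$ we have $|c_{i\al}|\le C(\la^*)^{|\al|}$ for $i+|\al|<n$.
\end{enumerate}
Then the Cauchy problem \eqref{CP} is well posed.

Suppose in addition that the coefficients are bounded with all their derivatives, that the principal ones are definable on $\Om$, and that {\rm(2)} holds with a single constant. Then \eqref{loss} holds for some $\ell$ and all $s$.
\end{theorem}

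\begin{demo}{Proof}
The function $\sum_j\la_j^2$ is a non-negative quadratic form in $\xi$. Its coefficients are polynomials in those of $p$. Let $a(t,x)$ be its trace. Then $a$ is smooth and locally definable, and $(\la^*)^2\le a\le nd\,(\la^*)^2$. So \ref{set}(A) holds, with $C_*$ depending only on $n$, $d$, and $c$.

(I) Assume first that the coefficients are bounded with all their derivatives, that (2) holds with a single constant, and that $a$ and the principal coefficients are $N$-monotone in $t$ for a single $N$. By \ref{def}, this includes the situation of the last assertion.

Condition (B) follows from lemma \ref{glaeser}. The last sum in \eqref{mu} is bounded. By lemma \ref{glaeser}, theorem \ref{var} applies with $r=\sqrt a$ to the function $a$ (with $l=2$) and to each principal coefficient $c_{i\al}$ with $\al\ne0$ (with $l=|\al|$). This gives (C). So proposition \ref{exist} applies.

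(II) In general, fix $R>VT$. Choose a smooth map $\pi:\R^d\to\R^d$ with compact support which is the identity on $\{|x|\le R\}$. Replace $a(t,x)$ and the $c_{i\al}(t,x)$ by $a(t,\pi(x))$ and $c_{i\al}(t,\pi(x))$. The new operator satisfies the assumptions of (I), with the same $C_*$ and the same $V$.

Cutting off the data, we obtain from proposition \ref{exist} a smooth solution of the original problem on the truncated cone $\{|x|\le R-Vt\}$. It is unique there. These solutions fit together as $R\to\infty$, and the speed of propagation is at most $V$.
\qed\end{demo}

\begin{examples}
(1) The theorem applies to $\p_t^4-3a\,\p_t^2\Delta+2a^2\Delta^2$, for every bounded smooth locally definable $a\ge0$.

(2) Definability cannot be omitted, by the example of \cite{CS82}.

(3) Condition \ref{main}(1) cannot be omitted. The operator $\p_t^2-2t\,\p_t\p_x+t^2\p_x^2$ has polynomial coefficients and no lower order terms. In the coordinates $(t,y)$, where $y=x+t^2/2$, it becomes $\p_t^2+\p_y$, whose Cauchy problem is ill posed. A subtler obstruction occurs if the roots collide only in some directions $\xi$; see \cite{BN08}.
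\end{examples}

\section{Second order equations}

For $n=2$ we can weaken the hypotheses on the principal part and on the lower order terms.

\subsection{}\label{set2}
Consider the operator with smooth coefficients
\[
P=\p_t^2-a\sum_{j,l=1}^dA_{jl}\,\p_{x_j}\p_{x_l}+\sum_{j=1}^db_j\,\p_{x_j}+b_0\,\p_t+c .
\]
Assume that $a\ge0$ is bounded, and that the real symmetric matrix $(A_{jl})$ is bounded and uniformly positive definite. Put $b:=(b_1,\dots,b_d)$. We say that $a$ has \emph{finite order} if at each zero of $a$ some derivative $\p_t^ja$ is non-zero.

\begin{theorem}\label{second}
The Cauchy problem for the operator in \ref{set2} is well posed in each of the following cases.
\begin{enumerate}
\item The function $a$ is non-oscillating (for instance, locally definable), and on each compact subset of $\Om$
\[
|b|\le C\big(\sqrt a+D\sqrt a\big).
\]
\item The function $a$ is real analytic near $\Om$ or has finite order, and on each compact subset of $\Om$, for some $K$,
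\[
|b|\le C\Big(\sqrt a+D\sqrt a+\sum_{j=2}^Ka^{\frac12-\frac1j}\,|\p_t^ja|^{\frac1j}\Big).
\]
\end{enumerate}
\end{theorem}

\begin{demo}{Proof}
As in \ref{main}(II), we may assume that the coefficients depend on $x$ through a compactly supported map $\pi$. Then all hypotheses hold uniformly. Conditions \ref{set}(A) and (B) are clear. It remains to verify (C). For $0<t<T$ we have $|\p_ta|\le2\rho\,D\sqrt a$, and hence
\[
\mu\le C\big(1+(D\sqrt a)/\rho+|b|/\rho\big).
\]

If $a$ is non-oscillating, in particular if it is analytic, put $r:=\sqrt a$. If $a$ has finite order, cover its zeros in $[0,T]\times\pi(\R^d)$ by finitely many open boxes, on each of which some $\p_t^ja$ with $j\ge1$ has no zero. Choose $\epsilon>0$ such that $a>\epsilon^2$ outside these boxes, and put $r:=\min\{\sqrt a,\epsilon\}$. By Rolle's theorem, $r$ is $N$-monotone in $t$ for some $N$.

In either case $\tilde\rho:=(r^2+\de^2)^{1/2}$ satisfies $\tilde\rho\le\rho\le C\tilde\rho$. So the curves in (C) are causal for $\tilde\rho$, with a larger $L$. Moreover, $(D\sqrt a)/\rho\le C+(Dr)/\tilde\rho$. By theorem \ref{var}, applied with $c=r$ and $l=1$, the integral of $(D\sqrt a)/\rho$ along these curves is $O(\log(1/\de))$. This proves (1).

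In case (2) we may enlarge $K$ so that
\begin{equation}\label{ode}
|\p_t^{K+1}a|\le C\sum_{j=0}^K|\p_t^ja| .
\end{equation}
If $a$ has finite order, this follows from compactness. If $a$ is analytic, it follows from compactness and the Noetherianity of the rings of analytic germs. Put
\[
\om:=\max_{1\le j\le K}\big(|\p_t^ja|/\rho^2\big)^{1/j}.
\]
Then $|b|/\rho\le C(1+(D\sqrt a)/\rho+\om)$ and $\om\le C\de^{-2}$. So (C) is a consequence of the following weak type estimate.

\begin{claim*}[3]
There are constants $R$, $h_0$, and $C$ such that, for $h\le h_0$ and every causal curve $\ga$, the set $\{t:\om(t,\ga(t))\ge R/h\}$ has measure at most $Ch$.
\end{claim*}

We may assume that $\ga$ is defined on a short interval. Let $t_0$ belong to the set in question, and let $I$ be one of the intervals $[t_0-h,t_0]$ and $[t_0,t_0+h]$, contained in the domain of $\ga$. Put
\[
y:=\rho(\cdot,\ga(t_0))^2,\qquad Y:=\max_{j\le K}|y^{(j)}(t_0)|\,h^j .
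\]
If $R\ge1$, then $Y\ge R\,y(t_0)$. The function $y$ also satisfies \eqref{ode}. By Gronwall's lemma, $|y^{(K+1)}|\le Ch^{-K}Y$ for $h\le1$. So on $I$ the function $y$ differs from its Taylor polynomial of degree $K$ at $t_0$ by at most $ChY$. The maximum modulus of this polynomial on $I$ is at least $Y/C$. For small $h_0$ we conclude that $\max_Iy\ge R\,y(t_0)/C$.

If $R$ is large, it follows that $\max_I\tilde\rho(\cdot,\ga(t_0))\ge5\tilde\rho_\ga(t_0)$. By \eqref{close}, we then have $\max_I\tilde\rho_\ga\ge4\tilde\rho_\ga(t_0)$. Consequently, any points $s_0<\dots<s_k$ of the set with $s_i-s_{i-1}\ge h$ satisfy the hypothesis of lemma \ref{peaks}, and so $k\le2^N$. The set is therefore covered by $2^N+1$ intervals of length $2h$. This proves claim (3) and the theorem.
\qed\end{demo}

\begin{examples}
(1) Equation $(*)$ is the case $A_{jl}=\de_{jl}$ with no lower order terms. The divergence form $\p_t^2-\operatorname{div}(a\nabla)$ is also covered, since $|\nabla_xa|\le C\sqrt a$ locally.

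(2) For $a=t^{2j}$ and $b=(t^l,0,\dots,0)$, the condition in \ref{second}(1) reads $l\ge j-1$. This is necessary for well-posedness \cite{IP74}. If $\p_t^2a\ne0$ at the zeros of $a$, then \ref{second}(2) imposes no condition on $b$, as expected for effectively hyperbolic operators.
\end{examples}

\begin{remark}
We do not prove that the Levi conditions in \ref{main} and \ref{second} are necessary in general. Moreover, condition \ref{main}(1) is stronger than the condition $\la_i^2+\la_j^2\le C(\la_i-\la_j)^2$, $i\ne j$, of \cite{CO99} and \cite{ST07}, which allows several roots to be much smaller than the largest one. We do not know whether the latter suffices for definable coefficients which depend on both $t$ and $x$.
\end{remark}

\end{document}
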